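# Well-posedness of the inviscid primitive equations under the Miles–Howard condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the inviscid, non-diffusive primitive equations in a two- or three-dimensional channel are locally well-posed for Sobolev data of any size whose Richardson number exceeds $1/4$. Data in $H^s$, $s\ge8$, give unique solutions in $C_tH^{s-1/2}$, depending continuously on the data. The hydrostatic limit holds with rate $\varepsilon^2$. Both the threshold $1/4$ and the loss of half a derivative are sharp. We also prove well-posedness for the free-surface isopycnal system of Adim, Bianchini and Duchêne with the thickness diffusivity removed. The proofs rest on an energy inequality for half-order time integrals along particle paths.

## 1. Introduction

Let $d\in\{1,2\}$, $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\Omega=\mathbb T^d\times(0,1)$, with coordinates $(x,z)$ and $\nabla=(\nabla_x,\partial_z)$. Let $v=(u,w)$ be the velocity, $b$ the buoyancy, and $D=\partial_t+v\cdot\nabla$. For an aspect ratio $\varepsilon\in[0,1]$, consider

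$$
Du+\Gamma u+\nabla_xp=0,\quad \varepsilon^2Dw+\partial_zp=b,\quad Db=0,\quad \operatorname{div}v=0,\quad w|_{z=0,1}=0. \tag{$E_\varepsilon$}
$$

The Coriolis matrix $\Gamma$ is constant and antisymmetric, and may vanish. For $\varepsilon>0$ this is the Euler–Boussinesq system. For $\varepsilon=0$ it is the system of inviscid primitive equations, also called the hydrostatic Euler–Boussinesq equations.

The unknown is $W=(u,\varepsilon w,b)$. The last two equations say that

$$
w=-\int_0^z\nabla_x\cdot u\,dz',\qquad \nabla_x\cdot\int_0^1u\,dz=0, \tag{1.1}
$$

and all data are assumed to satisfy (1.1). Thus $w$ has one derivative less than $u$, and the usual energy method fails for $(E_0)$. Put

$$
\mu(W)=\min_{\overline\Omega}\Big(\partial_zb-\tfrac14|\partial_zu|^2\Big).
$$

The condition $\mu>0$ says that the stratification is stable and the Richardson number $\partial_zb/|\partial_zu|^2$ exceeds $1/4$. Miles [Mi] and Howard [Ho] showed that it excludes growing normal modes of steady shear flows.

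### Previous results

- The system $(E_0)$ is locally well-posed for analytic data [KTVZ]; see [GILT] for the effect of rotation.
- For constant $b$, $d=1$ and convex velocity profiles, Sobolev well-posedness and the hydrostatic limit are due to Brenier, Grenier, and Masmoudi and Wong [Br, G, MW]. For general profiles that problem is ill-posed [R, HN].
- With stable stratification, Bianchini and Duchêne [BD] proved Sobolev well-posedness and the hydrostatic limit after adding a thickness diffusivity. The justification of the bilayer model in [ABD] also relies on this diffusivity.
- The existence theories for the non-hydrostatic stratified equations in [DLS, F] are not uniform in $\varepsilon$ for data and shear of size one.
- Bianchini, Coti Zelati and Ertzbischoff [BCE] proved ill-posedness and failure of the hydrostatic limit near a stably stratified shear with small Richardson number.

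Chumakova et al. [C+] proposed the Miles–Howard condition as a hyperbolicity criterion for unsteady hydrostatic flows. Well-posedness in finite regularity under this condition is stated as an open problem in [BD] and [F]. Both well-posedness and the hydrostatic limit are stated as open in [BCE]. We settle both questions.

### New results

Let $\mathcal O^s$ be the set of $W=(u,0,b)\in H^s(\Omega)$ satisfying (1.1) and $\mu(W)>0$. We write $\|\cdot\|$ for the $L^2$ norm.

**Theorem 1 (well-posedness).** *Let $s\ge8$ be real and $W_0\in\mathcal O^s$.*

*(a) The system $(E_0)$ has a unique maximal solution $W\in C([0,T^*);\mathcal O^6)$ with datum $W_0$, and $T^*>0$. It belongs to $C([0,T^*);H^{s-1/2})$, and it is smooth if $W_0$ is smooth.*

*(b) If $T^*<\infty$, then $\|W(t)\|_{H^6}+\mu(W(t))^{-1}$ is unbounded as $t\uparrow T^*$.*

*(c) For $T<T^*$, the solution map is defined and continuous from a neighbourhood of $W_0$ in $\mathcal O^s$ to $C([0,T];H^{s-1/2})$. On this neighbourhood,*

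$$
\sup_{[0,T]}\|W_1-W_2\|^2\le C\,\|(W_1-W_2)(0)\|\,\|(W_1-W_2)(0)\|_{H^1}.
$$

No smallness, convexity or monotonicity of $u$ is assumed, and $b$ need not be constant on the boundary.

**Theorem 2 (hydrostatic limit).** *Let $W$ be as in Theorem 1 and $T<T^*$. Suppose that $(u_0^\varepsilon,\varepsilon w_0^\varepsilon,b_0^\varepsilon)$ is bounded in $H^8$ and that $(u_0^\varepsilon,b_0^\varepsilon)\to(u_0,b_0)$ in $H^2$. Then, for small $\varepsilon$, the solution $W^\varepsilon$ of $(E_\varepsilon)$ exists on $[0,T]$, is uniformly bounded in $H^7$, and satisfies*

$$
\sup_{[0,T]}\|(u^\varepsilon-u,b^\varepsilon-b)\|\le C\big(\varepsilon^2+\|(u_0^\varepsilon-u_0,b_0^\varepsilon-b_0)\|_{H^2}\big).
$$

**Theorem 3 (sharpness).** *Let $d=1$, $s\ge8$ and $T>0$.*

*(a) Let $R>1/4$ and $s'>s-1/2$. There are smooth data converging in $H^s$ to the Couette flow $(u,b)=(z,Rz)$ whose solutions $W_n$ of $(E_0)$ exist on $[0,T]$ and satisfy $\|W_n(T)\|_{H^{s'}}\to\infty$.*

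*(b) For every $R\in(0,1/4)$ there is a smooth steady state $(u,b)=(U(z),B(z))$, with $U'>0$ and $B'=R\,U'^2$, having linear modes proportional to $e^{in(x-ct)}$ for all $n\ge1$, with a fixed $c$ such that $\operatorname{Im}c>0$. The conclusion of Theorem 1(c) fails on every $H^s$ neighbourhood of this state.*

Finally, consider the free-surface, non-Boussinesq system in isopycnal coordinates $(x,r)\in\Omega$, with a smooth density $\rho:[0,1]\to(0,\infty)$:

$$
\begin{gathered}
\partial_th+\nabla_x\cdot(hu)=0,\qquad \partial_tu+u\cdot\nabla_xu+\Gamma u+\rho^{-1}\nabla_x\Psi=0,\\
\Psi=\rho\int_0^rh\,dr'+\int_r^1\rho h\,dr'.
\end{gathered}\tag{I}
$$

For $d=1$ this is, up to notation and periodicity in $x$, system (1.1)–(1.2) of [ABD] with zero diffusivity. For (I) we put $\eta=\int_0^rh\,dr'$, $W=(u,\eta)$, and

$$
|W|_k=\|W\|_{H^k(\Omega)}+\|\eta|_{r=1}\|_{H^k(\mathbb T^d)},\qquad
\mu_I(W)=\min_{\overline\Omega}\min\Big\{h,\,-\frac{\rho'h}{\rho}-\frac{|\partial_ru|^2}4\Big\}.
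$$

The condition $\mu_I>0$ is the Miles–Howard condition in these coordinates.

**Theorem 4 (free surface).** *Let $k\ge8$ be an integer, $|W_0|_k<\infty$ and $\mu_I(W_0)>0$. There is $T>0$, depending only on $\rho$, $\Gamma$ and upper bounds for $|W_0|_8$ and $\mu_I(W_0)^{-1}$, such that (I) has a unique solution with $\sup_{[0,T]}|W|_{k-1}<\infty$. The solution depends continuously on the datum, from the norm $|\cdot|_k$ to $C([0,T];H^{k-2})$.*

The index 8 is not optimized, and we do not treat the borderline case $\mu=0$. A thin pycnocline carrying a velocity jump of size one has small Richardson number, so Theorem 4 does not give the sharp-stratification limit of [ABD] without diffusivity.

### The idea

For a normal mode of speed $c$ on a shear $U(z)$, Howard [Ho] divides the vertical velocity by $(U-c)^{1/2}$. We read this as applying $D^{-1/2}$, the half-order integral along particle paths, which makes sense for any flow.

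We transport the velocity as a vector and the pressure gradient as a covector. Half-integration then preserves divergence-free fields and gradients, so the pressure does no work. In the resulting energy identity the shear term is, to leading order, an exact time derivative. It replaces $\partial_zb$ by $\partial_zb-|\partial_zu|^2/4$ in the energy.

Throughout, $\partial^\beta$ denotes a space-time derivative. It is *tangential* if it involves only $t$ and $x$. Constants never depend on $\varepsilon$, but may depend on $\Gamma$ and on an upper bound for $T$.

## 2. Half-integrals

Let $X$ be a Hilbert space. For continuous $\varphi:[0,T]\to X$ and a kernel $K(t,\tau)\in\mathcal L(X)$, $0\le\tau\le t\le T$, define

$$
J_K\varphi(t)=\frac1{\sqrt\pi}\int_0^t\frac{K(t,\tau)\varphi(\tau)}{\sqrt{t-\tau}}\,d\tau,\qquad J=J_{\mathrm{Id}},\qquad [\varphi]_t=\sup_{\tau\le t}\|J\varphi(\tau)\|.
$$

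Direct computation gives $J^2\varphi=\int_0^t\varphi$ and

$$
\|J\varphi(t)-J\varphi(t')\|\lesssim(t-t')^{1/2}\sup_{[0,t]}\|\varphi\|\qquad(t'\le t). \tag{2.1}
$$

In particular $J$ is injective and $[\varphi]_t\lesssim\sup_{[0,t]}\|\varphi\|$. For $\varphi\in C^1$,

$$
J\partial_t\varphi=\partial_tJ\varphi-(\pi t)^{-1/2}\varphi(0). \tag{2.2}
$$

**Lemma 2.1.**

*(a) If $K\in C^1$, then $\|J_K\varphi(t)\|\lesssim\|K\|_{C^1}[\varphi]_t$. In particular, $[c\varphi]_t\lesssim\|c\|_{C^1}[\varphi]_t$ for $c\in C^1([0,T];\mathcal L(X))$.*

*(b) Let $K\in C^m$, $m\ge1$, and $K(t,t)=0$. There are kernels $K^\sharp,K^\flat$, with $C^{m-1}$ norms $\lesssim\|K\|_{C^m}$, both equal to $\frac12\partial_tK$ on the diagonal, such that*

$$
\partial_tJ_K\varphi=J_{K^\sharp}\varphi,\qquad J_K\partial_t\varphi=J_{K^\flat}\varphi-(\pi t)^{-1/2}K(t,0)\varphi(0).
$$

*The second identity is for $\varphi\in C^1$.*

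*(c) For $\varphi\in C^1$,*

$$
[\varphi]_t\lesssim\|\varphi(0)\|+\int_0^t[\partial_t\varphi]_\tau\,d\tau, \tag{2.3}
$$

$$
\|\varphi(t)\|\le\|\varphi(0)\|+C\min\Big\{t^{1/2}[\partial_t\varphi]_t,\ [\varphi]_t^{1/2}[\partial_t\varphi]_t^{1/2}\Big\}. \tag{2.4}
$$

*Proof.* (a) Subtract $K(t,t)J\varphi(t)$. The remaining kernel $(t-\tau)^{-1/2}(K(t,\tau)-K(t,t))$ vanishes at $\tau=t$, and its $\tau$-derivative is $O((t-\tau)^{-1/2})$. Integrate by parts and use $\|\int_0^\tau\varphi\|=\|J^2\varphi(\tau)\|\lesssim[\varphi]_t$.

(b) Differentiation and integration by parts give the identities with

$$
K^\sharp=\partial_tK-\frac{K}{2(t-\tau)},\qquad K^\flat=-\partial_\tau K-\frac K{2(t-\tau)}.
$$

The quotient $K/(t-\tau)=\int_0^1(\partial_tK)(\tau+\theta(t-\tau),\tau)\,d\theta$ is $C^{m-1}$. On the diagonal it equals $\partial_tK=-\partial_\tau K$.

(c) We have $\varphi=\varphi(0)+J(J\partial_t\varphi)$. Applying $J$ gives (2.3). By (2.1),

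$$
\|\varphi(t)-\varphi(t')\|\lesssim(t-t')^{1/2}[\partial_t\varphi]_t,\qquad \Big\|\int_{t'}^t\varphi\Big\|\lesssim(t-t')^{1/2}[\varphi]_t.
$$

This gives the first bound in (2.4). Given $\ell>0$, compare $\varphi(t)$ with its mean over $[t-\ell,t]$ if $\ell\le t$, and with $\varphi(0)$ otherwise. We obtain

$$
\|\varphi(t)\|\le\|\varphi(0)\|+C\ell^{-1/2}[\varphi]_t+C\ell^{1/2}[\partial_t\varphi]_t.
$$

Optimize in $\ell$. ∎

## 3. The energy inequality

In the next lemma all functions depend on $t$ and on a label $y\in\Omega$, and no derivative in $y$ occurs. Vectors and matrices in dimension $d+1$ are split into horizontal and vertical blocks, indexed by $h$ and $z$.

Let $A$ be a matrix, let $a,N$ be scalars, and put $S=A_{hz}\in\mathbb R^d$. Assume that $T\le M$, that $A,a,N$ are bounded by $M$ in $C^2([0,T];L^\infty)$, and that

$$
a\ge1/M,\qquad N-\tfrac14a|S|^2\ge1/M. \tag{3.1}
$$

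Let $\partial_tF=AF$, $F(0)=\mathrm{Id}$. Suppose that $Z=(q,\varepsilon w,\zeta)\in C^1_tL^2$, that $w$ and $f=(f_q,f_w,f_\zeta)$ belong to $C_tL^2$, and that

$$
\begin{gathered}
v=(q-S\zeta,\ w),\qquad \partial_t\zeta=w+f_\zeta,\\
\alpha=\big(-\partial_t(aq)+f_q,\ \ -\varepsilon\partial_t(\varepsilon w)-N\zeta+\varepsilon f_w\big).
\end{gathered}\tag{3.2}
$$

In the applications, $v$ is a velocity perturbation, $\zeta$ a vertical displacement and $\alpha$ a pressure gradient. Define

$$
\tilde v=FJ(F^{-1}v),\qquad \tilde\alpha=F^{-\top}J(F^\top\alpha),\qquad \Pi(t)=\int_0^t\!\!\int_\Omega\tilde\alpha\cdot\tilde v\,dy\,d\tau,
$$

$$
e(t)=t^{-1/2}\|Z(0)\|+[Z]_t+[f]_t,\qquad E(t)=\int_0^te.
$$

**Lemma 3.1.** *With constants depending only on $M$,*

$$
C^{-1}\|JZ(t)\|^2+\Pi(t)\le C\big([Z]_t+E(t)\big)E(t). \tag{3.3}
$$

*If $\varepsilon=0$, then also $\|\tilde\alpha_z(t)\|\lesssim[Z]_t+E(t)$.*

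*Proof.* Write $\mathsf B$ for any function with $\|\mathsf B(t)\|\lesssim e(t)$, and $\mathsf P$ for any function of the form $\int_0^t\mathsf B$. Then $\|\mathsf P\|\lesssim E\lesssim e$. Hence each $\mathsf P$ is a $\mathsf B$, and a $C^1$ coefficient times a $\mathsf P$ is a $\mathsf P$.

Let $c$ be a $C^2$ coefficient. If $\varphi$ is a component of $Z$ or $f$, and $K\in C^2$, then

$$
J_K(c\varphi)=K(t,t)\,c\,J\varphi+\mathsf P, \tag{R1}
$$

and this is a $\mathsf B$. To see this, apply parts (b) and then (a) of Lemma 2.1 to the kernel $K(t,\tau)c(\tau)-K(t,t)c(t)$.

If $\varphi$ is a component of $Z$ and $K\in C^3$, then

$$
J_K\partial_t(c\varphi)=\tfrac12(\partial_tK)(t,t)\,c\,J\varphi+\mathsf P\qquad\text{if }K(t,t)=0, \tag{R2}
$$

$$
J_K\partial_t(c\varphi)=c\,\partial_tJ\varphi+\mathsf B\qquad\text{if }K(t,t)=\mathrm{Id}. \tag{R3}
$$

Rule (R2) follows from Lemma 2.1(b) and (R1) for $K^\flat$. The initial term is a $\mathsf P$ because $K(t,0)=O(t)$. Rule (R3) follows from (R2) for $K-\mathrm{Id}$, together with (2.2) and (R1).

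Now $\tilde v=J_Gv$ and $\tilde\alpha=J_H\alpha$, where $G(t,\tau)=F(t)F(\tau)^{-1}$ and $H=G^{-\top}$. These kernels are $C^3$. On the diagonal,

$$
G=H=\mathrm{Id},\qquad \partial_tG_{hz}=S,\qquad\partial_tH_{zh}=-S^\top.
$$

Write $JZ=(Q,Y,\Theta)$. The rules give

$$
\begin{aligned}
\tilde v_h&=J_{G_{hh}}(q-S\zeta)+J_{G_{hz}}(\partial_t\zeta-f_\zeta)=Q-\tfrac12S\Theta+\mathsf P,\\
\tilde v_z&=J_{G_{zh}}(q-S\zeta)+J_{G_{zz}}(\partial_t\zeta-f_\zeta)=\partial_t\Theta+\mathsf B,\\
\varepsilon\tilde v_z&=\varepsilon J_{G_{zh}}(q-S\zeta)+J_{G_{zz}}(\varepsilon w)=Y+\mathsf P,\\
-\tilde\alpha_h&=-J_{H_{hh}}\alpha_h-J_{H_{hz}}\alpha_z=a\,\partial_tQ+\mathsf B,\\
-\tilde\alpha_z&=-J_{H_{zh}}\alpha_h-J_{H_{zz}}\alpha_z=\big(N\Theta-\tfrac12aS\cdot Q+\mathsf P\big)+\varepsilon(\partial_tY+\mathsf B).
\end{aligned}
$$

The last line proves the assertion on $\tilde\alpha_z$. Multiplying, we find

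$$
\begin{aligned}
-\tilde\alpha\cdot\tilde v={}&(a\partial_tQ+\mathsf B)\cdot(Q-\tfrac12S\Theta+\mathsf P)\\
&+(N\Theta-\tfrac12aS\cdot Q+\mathsf P)(\partial_t\Theta+\mathsf B)+(\partial_tY+\mathsf B)(Y+\mathsf P).
\end{aligned}
$$

The terms containing neither $\mathsf B$ nor $\mathsf P$ add up to $\frac12\partial_t\mathcal E+O(|JZ|^2)$, where

$$
\begin{aligned}
\mathcal E&=a|Q|^2-a(S\cdot Q)\Theta+N\Theta^2+Y^2\\
&=a\big|Q-\tfrac12S\Theta\big|^2+\big(N-\tfrac14a|S|^2\big)\Theta^2+Y^2.
\end{aligned}
$$

By (3.1), $\mathcal E\gtrsim|JZ|^2$. Also $\mathcal E(0)=0$.

The other terms have the form $\mathsf B\cdot JZ$, $\mathsf B\cdot\mathsf P$ or $\mathsf P\cdot\partial_tJZ$. The last equals $\partial_t(\mathsf P\cdot JZ)+\mathsf B\cdot JZ$. So every error term, including $O(|JZ|^2)$, has integral $O(([Z]_t+E)E)$ over $(0,t)\times\Omega$. This proves (3.3). ∎

From now on, for a function $\varphi$ of the Eulerian variables, $[\varphi]_t$ means $[\varphi\circ\Phi]_t$, where $\Phi$ is the flow of the transport operator $D$ in use. Lemma 2.1 then applies with $D$ in place of $\partial_t$.

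**Proposition 3.2.** *Let $V$ be divergence-free and tangent to $\partial\Omega$. Put $D=\partial_t+V\cdot\nabla$ and $S=\partial_zV_h$. Assume that $T$ and the space-time norms $\|V\|_{C^3}$, $\|N\|_{C^2}$ are at most $M$, and that $N-|S|^2/4\ge1/M$. Let $W=(u,\varepsilon w,b)$ and $v=(u,w)$ satisfy*

$$
\begin{gathered}
Du+Sw+\nabla_xp=g_u,\qquad\varepsilon^2Dw+\partial_zp-b=\varepsilon g_w,\qquad Db+Nw=g_b,\\
\operatorname{div}v=0,\qquad w|_{z=0,1}=0,
\end{gathered}\tag{3.4}
$$

*with $W,DW,v,g\in C_tL^2$. Then*

$$
[W]_t\le C(M)\Big(\|W(0)\|+\int_0^t[g]_\tau\,d\tau\Big).
$$

*Proof.* Put $\zeta=-b/N$ and $q=u+S\zeta$, and compose all functions with $\Phi$. Then (3.2) holds with $A=\nabla V$, $F=\nabla_y\Phi$, $a=1$, $\alpha=\nabla p$, and

$$
f_\zeta=-g_b/N-b\,D(1/N),\qquad f_q=g_u+Sf_\zeta+\zeta DS,\qquad f_w=g_w.
$$

By Lemma 2.1(a), $[Z]_t$ and $[W]_t$ are comparable, and $[f]_t\lesssim[g]_t+[W]_t$.

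We have $F^\top\alpha=\nabla_y(p\circ\Phi)$. Since $\Phi$ preserves volume and the boundary, $F^{-1}v$ is divergence-free in $y$ and tangent to $\partial\Omega$. The operator $J$ acts only in time, so it preserves these properties. As $\tilde\alpha\cdot\tilde v=J(F^\top\alpha)\cdot J(F^{-1}v)$, we get $\Pi=0$.

Hence (3.3) gives $[Z]_t\lesssim E(t)$. Apply Gronwall's lemma. ∎

## 4. Nonlinear estimates

For $M\ge1$, we say that a solution $W\in C([0,T];H^6)$ of $(E_\varepsilon)$ satisfies $(H_M)$ if

$$
T\le M,\qquad\|W(t)\|_{H^6}\le M,\qquad\mu(W(t))\ge1/M\qquad(0\le t\le T).
$$

In this section constants depend on $M$ and on the number of derivatives.

### Time derivatives and products

Let $\mathbb P_\varepsilon$ be the $L^2$-orthogonal projection onto the closure of the triples $(u,\varepsilon w,b)$ satisfying (1.1). Subtracting $\int_0^zb$ from the pressure turns $(E_\varepsilon)$ into

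$$
\partial_tW=-\mathbb P_\varepsilon\Big(v\cdot\nabla W+\big(\Gamma u+\nabla_x\textstyle\int_0^zb,\ 0,\ 0\big)\Big). \tag{4.1}
$$

The projection is bounded on each $H^k$, uniformly in $\varepsilon$. For $\varepsilon=0$ it acts on $u$ by $u\mapsto u-\nabla_x\Delta_x^{-1}\nabla_x\cdot\int_0^1u$. For $\varepsilon>0$ it commutes with $\nabla_x$, and the image $(f',g')$ of the first two components $(f,g)$ satisfies

$$
\partial_zg'=-\varepsilon\nabla_x\cdot f',\qquad\partial_zf'-\varepsilon\nabla_xg'=\partial_zf-\varepsilon\nabla_xg.
$$

The bound follows by induction on the number of $z$-derivatives.

A *factor* is either a component of $\partial^\beta W$, which has *order* $|\beta|$, or $\partial^\beta w$, which has order $|\beta|+1$. Put $n_k=\|W(t)\|_{H^k}$.

**Lemma 4.1.** *Assume $(H_M)$. A factor of order $k$ has $L^2$ norm $\lesssim n_k$. So does a product of two factors of orders $i,j\le k$ with $i+j\le k+3$.*

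*Proof.* We first derive the product bound from the factor bound, using only additional spatial derivatives. If $\min(i,j)\le3$, the embedding $H^2\subset L^\infty$ gives the bound $n_5n_k$. Otherwise $4\le i,j\le k-1$. Then $H^1\subset L^4$ and interpolation give the bound $n_{i+1}n_{j+1}\lesssim n_5n_k$.

We prove the factor bound by induction on the number of time derivatives. By (1.1), the bound for $W$ implies the bound for $w$. If $|\beta|=k$ and $\partial^\beta$ contains a time derivative, (4.1) bounds $\|\partial^\beta W\|$ by norms of factors and products with fewer time derivatives. Their orders are at most $k$, with sum at most $k+1$. ∎

In particular, $(H_M)$ bounds $(v,b)$ in $C^3([0,T]\times\overline\Omega)$.

### The tame estimate

**Proposition 4.2.** *A smooth solution of $(E_\varepsilon)$ satisfying $(H_M)$ obeys, for every integer $k\ge7$,*

$$
\sup_{[0,T]}\|W\|_{H^k}^2\lesssim\|W(0)\|_{H^k}\|W(0)\|_{H^{k+1}}.
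$$

*Proof.* Let $\mathcal N_k(t)=\sum_{|\beta|\le k}[\partial^\beta W]_t$, taken along the flow of $v$. By Lemma 2.1(a), $[D\partial^\beta W]_t\lesssim\mathcal N_{|\beta|+1}(t)$. In view of (2.4), it suffices to prove

$$
\mathcal N_k(T)\lesssim n_k(0)\qquad(k\ge7). \tag{4.2}
$$

Put $X(t)=n_k(0)+\mathcal N_k(t)$. By (2.4), $\sup_{[0,t]}n_{k-1}\lesssim X(t)$.

*Step 1: source terms.* Call a term *admissible* if it is a factor of order at most $k$, or a product of two such factors whose orders have sum at most $k+2$. We claim that every admissible term $g$ satisfies $[g]_t\lesssim X(t)$.

If all orders are at most $k-1$, Lemma 4.1 gives $\|g\|\lesssim n_{k-1}$, which suffices. If one factor has order $k$, the other has order at most 2 and is bounded in $C^1$. By Lemma 2.1(a), it then suffices to estimate the factor of order $k$. For $\partial^\beta W$ this is the definition of $\mathcal N_k$.

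For $\partial^\beta w$ with $|\beta|=k-1$, apply $\partial^\beta$ to

$$
w\,\partial_zb=-\partial_tb-u\cdot\nabla_xb.
$$

This expresses $(\partial_zb)\partial^\beta w$ as a sum of admissible terms of the kinds already treated. Since $1/\partial_zb$ is bounded in $C^1$, the claim follows.

*Step 2: tangential derivatives.* Let $\partial^\beta$ be tangential, with $1\le|\beta|\le k$. Then $\partial^\beta(u,w,b,p)$ solves (3.4) with $V=v$ and $N=\partial_zb$, and the sources are sums of admissible terms.

Indeed, all terms of $[\partial^\beta,v\cdot\nabla]W$ are admissible except possibly $\partial^\beta w\,\partial_zW$. In the equations for $u$ and $b$, that term is on the left side of (3.4). In the vertical equation it equals $-\partial^\beta(\varepsilon w)\nabla_x\cdot u$, which is admissible. Proposition 3.2 and Lemma 4.1 give

$$
[\partial^\beta W]_t\lesssim n_k(0)+\int_0^tX. \tag{4.3}
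$$

For $\beta=0$, the same bound follows from (2.3).

*Step 3: normal derivatives.* The vorticity $\omega=\partial_zu-\varepsilon^2\nabla_xw$ and $\partial_zb$ satisfy

$$
\begin{aligned}
D\omega&=-\nabla_xb-\Gamma\partial_zu-\partial_zv\cdot\nabla u+\big(\partial_{x_i}(\varepsilon v)\cdot\nabla(\varepsilon w)\big)_{i\le d},\\
D\partial_zb&=-\partial_zv\cdot\nabla b.
\end{aligned}\tag{4.4}
$$

Since $\partial_zw=-\nabla_x\cdot u$, the right sides are linear and quadratic in $\nabla W$. Apply $\partial^\gamma$ with $|\gamma|\le k-1$. All resulting sources, including the commutators with $v\cdot\nabla$, are admissible. By (2.3), the bound (4.3) holds for $\partial^\gamma\omega$ and $\partial^\gamma\partial_zb$.

Now use $\partial_zu=\omega+\varepsilon\nabla_x(\varepsilon w)$ and $\partial_z(\varepsilon w)=-\varepsilon\nabla_x\cdot u$. By induction on the number of $z$-derivatives, (4.3) holds for all $|\beta|\le k$. Gronwall's lemma gives (4.2). ∎

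### Differences

**Proposition 4.3.** *Let $W_1$ solve $(E_\varepsilon)$. Let $W_2$ solve it with forces $g=(g_u,g_b)$ in the equations for $u$ and $b$, with $\partial^\beta g\in C_tL^2$ for $|\beta|\le1$. Suppose that $T\le M$, $\|(v_i,b_i)\|_{C^3}\le M$ and $\mu(W_i)\ge1/M$. Put $W'=W_2-W_1$ and $|g|=\sup_t\sum_{|\beta|\le1}\|\partial^\beta g\|$. Then*

$$
\sup_{[0,T]}\|W'\|^2\lesssim\big(\|W'(0)\|+|g|\big)\big(\|W'(0)\|_{H^1}+|g|\big).
$$

*Proof.* Let bars denote averages of the two solutions, and primes their differences. Then

$$
v_2\cdot\nabla W_2-v_1\cdot\nabla W_1=\bar v\cdot\nabla W'+v'\cdot\nabla\overline W.
$$

Since $\mu$ is concave, $\mu(\overline W)\ge1/M$. Thus $W'$ solves (3.4) with $V=\bar v$ and $N=\partial_z\bar b$. The sources are $g$ and components of $W'$ with $C^1$ coefficients. Proposition 3.2 and Gronwall's lemma give $[W']_T\lesssim\|W'(0)\|+|g|$.

Put $X(t)=|g|+\sum_{|\beta|\le1}[\partial^\beta W']_t$. Solving the equation for $b'$ for $w'$ gives $[w']_t\lesssim X(t)$.

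Differentiate the system once tangentially, and also subtract the two versions of (4.4). The first operation gives a system (3.4). The second gives transport equations along $\bar v$ for $\omega'$ and $\partial_zb'$. In both, the sources are first derivatives of $g$ and linear combinations of $w'$ and $\partial^\beta W'$, $|\beta|\le1$. The coefficients involve at most two derivatives of $(\bar v,\bar b)$, so they are bounded in $C^1$.

By (4.1) with forcing, $\|\partial_tW'(0)\|\lesssim\|W'(0)\|_{H^1}+|g|$. Proposition 3.2 and (2.3) therefore give

$$
X(t)\lesssim\|W'(0)\|_{H^1}+|g|+\int_0^tX.
$$

Gronwall's lemma and (2.4) complete the proof. ∎

## 5. Proofs of Theorems 1 and 2

We use one classical fact. For fixed $\varepsilon>0$, smooth data generate a unique local smooth solution of $(E_\varepsilon)$, which continues as long as its Sobolev norms stay bounded. This is the standard local theory for the Euler equations with the slip condition [T]. After rescaling, $(E_\varepsilon)$ differs from those equations only by a transported scalar and terms of order zero.

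**Proposition 5.1.** *Given $M,L\ge1$, there are $\delta,\tau\in(0,1)$ with the following property. Let $W^*$ solve $(E_0)$ on $[0,T]$ and satisfy $(H_M)$, where $T=0$ is allowed. Let $0\le\varepsilon\le\delta$, and let $W_0$ be a datum for $(E_\varepsilon)$ with*

$$
\|W_0\|_{H^8}\le L,\qquad\|W_0-W^*(0)\|_{H^1}\le\delta.
$$

*Then $(E_\varepsilon)$ has a solution on $[0,T+\tau]$ with datum $W_0$. It satisfies $(H_{4M})$ and $\|W\|_{H^7}\le C(M,L)$, and it is smooth if $W_0$ is smooth.*

*Proof.* First let $\varepsilon>0$ and let $W_0$ be smooth. As long as $(H_{4M})$ holds, Proposition 4.2 and Lemma 4.1 give

$$
\|W\|_{H^7}+\|\partial_tW\|_{H^6}\le C(M,L). \tag{5.1}
$$

Let $D^*=\partial_t+v^*\cdot\nabla$. With the pressure $p^*-\varepsilon^2\int_0^zD^*w^*$, the triple $(u^*,\varepsilon w^*,b^*)$ solves $(E_\varepsilon)$ with forces

$$
g_u=-\varepsilon^2\nabla_x\int_0^zD^*w^*\,dz',\qquad g_b=0,\qquad |g|\le C(M)\varepsilon^2. \tag{5.2}
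$$

By Proposition 4.3, $\|W-W^*\|\le C(M)\delta$ for $t\le T$, as long as $(H_{4M})$ holds.

Bounded sets of $H^7$ are precompact in $H^6$, and closed balls of $H^6$ are closed in $L^2$. Hence, for $\delta$ small in terms of $M$ and $L$, this closeness and (5.1) imply $\|W\|_{H^6}\le2M$. Interpolation also gives closeness in $C^1$, so $\mu(W)\ge1/(2M)$. The same argument applies to the datum.

For $T\le t\le T+\tau$ with $\tau$ small, (5.1) then gives $(H_{3M})$. By continuity, Proposition 4.2 and the classical continuation property, the solution exists on $[0,T+\tau]$.

For $\varepsilon=0$ and smooth data, apply this to $(u_0,\varepsilon w_0,b_0)$, after enlarging $L$ and decreasing $\delta$. By Proposition 4.2 and Lemma 4.1, every space-time derivative is bounded independently of $\varepsilon$. A subsequence converges to a smooth solution of $(E_0)$.

Finally, approximate an $H^8$ datum by smooth data, projected by $\mathbb P_\varepsilon$, adjusting $L$ and $\delta$ once more. By (5.1), a subsequence of the solutions converges in $C([0,T+\tau];H^6)$. ∎

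**Proof of Theorem 1.** Proposition 5.1 with $T=0$ gives local existence, and Proposition 4.3 gives uniqueness. So there is a maximal solution $W$.

Apply Proposition 5.1 with $W^*=W$ on $[0,T]$, $T<T^*$. This shows that smooth data give smooth solutions. If the quantity in (b) were bounded, $\tau$ would be independent of $T$, contradicting maximality. This proves (b).

It remains to prove the $H^{s-1/2}$ statements. We use the Bona–Smith method [BS] with frequency envelopes. Fix $T<T^*$ and an integer $k\ge s+1$. Extend the data to $\mathbb T^d\times\mathbb R$ by a fixed operator bounded on all Sobolev spaces of nonnegative order. Let $\Delta_l$, $l\ge0$, be Littlewood–Paley projections there, and put

$$
W_0^n=\mathbb P_0\Big(\sum_{l\le n}\Delta_lW_0\Big|_\Omega\Big),\qquad c_n=\sum_l2^{-|n-l|}2^{ls}\|\Delta_lW_0\|.
$$

The map $W_0\mapsto(c_n)$ is continuous from $H^s$ to $\ell^2$, and

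$$
\begin{aligned}
\|W_0^{n+1}-W_0^n\|_{H^j}&\lesssim2^{n(j-s)}c_n\qquad(j=0,1),\\
\|W_0^n\|_{H^j}&\lesssim2^{n(j-s)}c_n\qquad(j=k,k+1).
\end{aligned}
$$

Let $W_0$ now range over a small $H^s$ neighbourhood $\mathcal U$ of the given datum, and let $n\ge n_0$ with $n_0$ large. Proposition 5.1 gives solutions $W$ and $W^n$ on $[0,T]$, all satisfying $(H_{4M})$. Proposition 4.3 gives the inequality in (c), and also $W^n\to W$ in $C_tL^2$.

With $\sigma=s-\frac12$, Propositions 4.2 and 4.3 give, uniformly on $[0,T]$,

$$
\|W^{n+1}-W^n\|\lesssim2^{-n\sigma}c_n,\qquad\|W^{n+1}-W^n\|_{H^k}\lesssim2^{n(k-\sigma)}c_n.
$$

Since $H^\sigma=(L^2,H^k)_{\sigma/k,2}$, the series characterization of real interpolation spaces [BL, Chapter 3] yields

$$
\|W-W^n\|_{C_tH^\sigma}^2\lesssim\sum_{l\ge n}c_l^2.
$$

Thus $W\in C_tH^\sigma$, and the convergence is uniform on compact subsets of $\mathcal U$. For fixed $n$, the map $W_0\mapsto W^n$ is continuous into $C_tH^\sigma$, by the same two propositions and interpolation. So the limit map is continuous. ∎

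**Proof of Theorem 2.** By (1.1), $\|w_0^\varepsilon-w_0\|_{H^1}\lesssim\|u_0^\varepsilon-u_0\|_{H^2}$. Hence Proposition 5.1 applies for small $\varepsilon$. Compare $W^\varepsilon$ with $(u,\varepsilon w,b)$ using Proposition 4.3 and (5.2). ∎

## 6. Proof of Theorem 3

### (a) Half a derivative is lost

We reverse in time the classical $t^{-1/2}$ decay of perturbations of stratified Couette flow [Ha, BCD].

Let $\gamma=\frac12+i\sqrt{R-1/4}$, so that $\gamma(1-\gamma)=R$. The perturbation

$$
(u,w,b,p)=(\partial_z\psi,\,-\partial_x\psi,\,\gamma\partial_z\psi,\,\gamma\psi) \tag{6.1}
$$

solves the linearization of $(E_0)$ at $(z,Rz)$ whenever $(\partial_t+z\partial_x)\partial_z\psi=(1-\gamma)\partial_x\psi$.

Fix $0<\kappa<\min(1,s'-s+\frac12)$ and a nonzero $\phi\in C_c^\infty(1,2)$. Put $\ell=n^\kappa$. A solution on $[0,T]\times\mathbb T\times\mathbb R$ is

$$
\psi_n=e^{in(x-t/2)}\int e^{im(z-1/2)}\,m^{\gamma-2}\,\phi\Big(\frac{m-n(T-t)}{\ell}\Big)\,dm.
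$$

By Plancherel's theorem, $\|\partial_z\psi_n(t)\|^2\asymp\ell/(\ell+n(T-t))$. All frequencies are $O(n)$, and $|\partial^\beta\psi_n|\lesssim n^{|\beta|}$. Each integration by parts in $m$ gains a factor $(\ell|z-\frac12|)^{-1}$. So $\psi_n$ and all its derivatives are $O(n^{-\infty})$ away from $z=\frac12$.

Choose $\chi\in C_c^\infty(0,1)$ equal to 1 near $\frac12$, and put $a_n=n^{-s+1/2-\kappa}$. Let $W_n^{\rm app}$ be the Couette flow plus the real part of (6.1) with $\psi=a_n\chi\psi_n$. It satisfies incompressibility, the boundary conditions and hydrostatic balance exactly. Moreover:

- its initial distance from the Couette flow in $H^s$ is $O(a_nn^s(\ell/n)^{1/2})=O(n^{-\kappa/2})$;
- its perturbation of $(v,b)$ is $O(a_nn^4)=o(1)$ in $C^3$;
- its residual satisfies $|g|\lesssim a_n^2n^4+O(n^{-\infty})=o(a_n)$.

By Theorem 1(c), the exact solution $W_n$ with the same datum exists on $[0,T]$ for large $n$. By Proposition 4.3, $\|W_n-W_n^{\rm app}\|=o(a_n)$. Hence the part of $W_n(T)$ with horizontal frequencies $\pm n$ has $L^2$ norm $\gtrsim a_n$. Therefore $\|W_n(T)\|_{H^{s'}}\gtrsim n^{s'}a_n\to\infty$.

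### (b) The threshold is $1/4$

Profiles of constant Richardson number were treated for small $R$ in [BCE]. We give a construction for every $R<1/4$.

Suppose that $\operatorname{Im}c>0$ and that $\zeta\ne0$ solves

$$
((U-c)^2\zeta')'+B'\zeta=0,\qquad\zeta(0)=\zeta(1)=0.
$$

Then, for every $n$, a linear mode is

$$
(u,w,b,p)=e^{in(x-ct)}\big(-((U-c)\zeta)',\ in(U-c)\zeta,\ -B'\zeta,\ (U-c)^2\zeta'\big).
$$

Put $y=U(z)$, $\sigma(y)=U'(z)$ and $B'=RU'^2$. The problem becomes

$$
\partial_y\big(\sigma(y)(y-c)^2\partial_y\zeta\big)+R\sigma(y)\zeta=0,\qquad\zeta(\pm L)=0. \tag{6.2}
$$

Any smooth $\sigma>0$ on $[-L,L]$ arises in this way, after multiplication by a constant such that $\int dy/\sigma=1$.

We first solve (6.2) with $c=i$, with $\sigma=1$ for $|y|<y_0$, and with $\sigma$ equal to a constant $\sigma_1$ for $y_0<|y|<L$. Let $\nu=\sqrt{1/4-R}\in(0,\frac12)$. For real $\theta$, an inner solution is

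$$
\zeta_\theta=(1+iy)^{-1/2+\nu}+\theta y_0^{2\nu}(1+iy)^{-1/2-\nu}.
$$

It satisfies $\zeta_\theta(-y)=\overline{\zeta_\theta(y)}$. As $y_0\to\infty$, uniformly for small $|\theta|$,

$$
y_0\frac{\zeta_\theta'(y_0)}{\zeta_\theta(y_0)}\longrightarrow-\frac12+\nu\,\frac{1-\theta e^{-i\pi\nu}}{1+\theta e^{-i\pi\nu}}.
$$

On a small interval $|\theta|\le\theta_0$, this limit has negative real part, and its imaginary part has opposite signs at $\pm\theta_0$. Fix $y_0$ so large that $(\zeta_\theta'/\zeta_\theta)(y_0)$ has the same two properties.

Let $\varphi$ solve the outer equation with $\varphi(L)=0$ and $\varphi'(L)=1$. As $L\downarrow y_0$, we have $(L-y_0)(\varphi'/\varphi)(y_0)\to-1$. For $L$ close to $y_0$, the intermediate value theorem therefore gives a $\theta$ for which

$$
\sigma_1:=\frac{(\zeta_\theta'/\zeta_\theta)(y_0)}{(\varphi'/\varphi)(y_0)}
$$

is real and positive. Join $\zeta_\theta$ continuously to a multiple of $\varphi$ at $y_0$. By the choice of $\sigma_1$, $\sigma\partial_y\zeta$ is also continuous there. Extending by $\zeta(-y)=\overline{\zeta(y)}$ solves (6.2).

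To smooth $\sigma$, let $\Delta(c)=\zeta(L)$, where $\zeta$ solves the differential equation with $\zeta(-L)=0$ and $(\sigma\partial_y\zeta)(-L)=1$. This function is holomorphic for $\operatorname{Im}c>0$ and vanishes at $i$. It is not identically zero, since it tends to $\int dy/\sigma$ as $|c|\to\infty$. It depends continuously on $(\sigma,1/\sigma)\in L^1\times L^1$, locally uniformly in $c$. By Hurwitz's theorem, a zero near $i$ persists for a smooth positive approximation of $\sigma$.

Finally, suppose that the conclusion of Theorem 1(c) held near this state. Perturb the datum by $\delta$ times the real part of the $n$-th mode. The perturbation of the solution is $O(\delta)$ in $L^2$ and bounded in $H^6$. So it is $O(\delta^{2/3})$ in $H^2$, and the quadratic terms in (4.1) are $o(\delta)$ in $L^2$.

The difference quotients thus have a weak limit that solves the linearized equation. On each horizontal Fourier mode, that equation is an ODE with a bounded generator on $L^2(0,1)$. So the limit is the growing mode. The inequality in Theorem 1(c) then gives $e^{nT\operatorname{Im}c}\lesssim n^{1/2}$ for all $n$, which is false. ∎

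## 7. Proof of Theorem 4

In this section $W=(u,\eta)$, $h=\partial_r\eta$, $\eta|_{r=0}=0$, and constants may depend on $\rho$. Note that

$$
\partial_r\Psi=\rho'\eta,\qquad\Psi=\rho\eta\ \text{ on }\{r=1\}. \tag{7.1}
$$

Given a background $\overline W$, put $D=\partial_t+\bar u\cdot\nabla_x$ and $S=\partial_r\bar u$. Half-integrals are taken along the flow $\Phi$ of $(\bar u,0)$. We write $[\varphi]_t^+=[\varphi]_t+[\varphi|_{r=1}]_t$.

### Step 1: the basic estimate

Let $\overline W$ be bounded in $C^3$, with $\mu_I(\overline W)$ bounded below by a positive constant. Suppose that

$$
Dh+\bar h\nabla_x\cdot u=\partial_rg_1+g_2,\qquad Du+\rho^{-1}\nabla_x\Psi=g_0,\qquad g_1|_{r=0}=0. \tag{7.2}
$$

We claim that

$$
[u]_t+[\eta]_t^+\lesssim|W(0)|_0+\int_0^t\big([g_0]_\tau+[g_1]^+_\tau+[g_2]_\tau\big)\,d\tau. \tag{7.3}
$$

The field $v_E=(\bar hu-S\eta,\ D\eta-g_1)$ has divergence

$$
\chi=g_2+u\cdot\nabla_x\bar h-\eta\nabla_x\cdot S.
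$$

Compose all functions with $\Phi$, and put $F=\nabla_y\Phi$ and $j=\det F$. Lemma 3.1 applies with $\varepsilon=0$, $v=jv_E$, $\alpha=\nabla\Psi$, and

$$
q=j\bar hu,\qquad\zeta=j\eta,\qquad a=\frac\rho{j\bar h},\qquad N=-\frac{\rho'}j,
$$

$$
f_q=\rho g_0,\qquad f_w=0,\qquad f_\zeta=jg_1+\eta\,\partial_tj.
$$

Condition (3.1) follows from the lower bound on $\mu_I(\overline W)$.

Piola's identity gives $\operatorname{div}_y(F^{-1}v)=j\chi$. The vertical component of $F^{-1}v$ is $w=\partial_t\zeta-f_\zeta$, which vanishes at $r=0$. Hence

$$
\partial_t\Pi=\int_{r=1}J\Psi\,Jw-\int_\Omega J\Psi\,J(j\chi).
$$

Enlarge $e$ by adding $[g_2]_t$ and the boundary versions of $t^{-1/2}\|\zeta(0)\|$, $[\zeta]_t$ and $[f_\zeta]_t$. Enlarge $E$ accordingly, and put $\Sigma=[q]_t+[\zeta]_t^+$.

On $r=1$, (7.1), (R1) and (R3) give

$$
J\Psi=(\rho/j)\Theta+\mathsf P,\qquad Jw=\partial_t\Theta+\mathsf B.
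$$

As in Lemma 3.1, the boundary term therefore contributes $\frac12\int_{r=1}(\rho/j)\Theta(t)^2+O((\Sigma+E)E)$ to $\Pi(t)$.

In Eulerian variables, the $r$-derivative of $J\Psi$ is $\tilde\alpha_z$. Integrating down from $r=1$ and using Lemma 3.1 gives $\|J\Psi\|\lesssim\Sigma+E$. Also $\|J(j\chi)\|\lesssim e$. So the interior term contributes $O((\Sigma+E)E)$.

Thus (3.3) gives $\Sigma^2\lesssim(\Sigma+E)E$, and Gronwall's lemma proves (7.3).

### Step 2: higher derivatives

Let $W$ and $\overline W$ be smooth, with

$$
Dh+\bar h\nabla_x\cdot u=0,\qquad Du+\Gamma u+\rho^{-1}\nabla_x\Psi=0. \tag{7.4}
$$

The choice $\overline W=W$ gives (I).

Let $m_k(W;t)$ be the supremum over $[0,t]$ of the sum of the $L^2$ norms of all $\partial^\beta W$ and of all tangential $\partial^\beta\eta|_{r=1}$, with $|\beta|\le k$. Let $\mathcal N_k(W;t)$ be the sum of the norms $[\cdot]_t$ of the same functions. Put $X_k=\mathcal N_k+m_{k-1}$. We claim that, for $k\ge8$,

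$$
m_{k-1}(W;t)\le(1+Ct)\,m_{k-1}(W;0)+Ct^{1/2}\mathcal N_k(W;t), \tag{7.5}
$$

$$
X_k(W;t)\le C\,m_k(W;0)+C\int_0^t\big(X_k(W;\tau)+X_k(\overline W;\tau)\big)\,d\tau. \tag{7.6}
$$

Here $C$ depends on the lower bound for $\mu_I(\overline W)$ and on $m_{k'}(W;t)$ and $m_{k'}(\overline W;t)$, where $k'=\lfloor k/2\rfloor+3$. Note that $k'=7$ for $k=8$, and $k'\le k-2$ for $k\ge9$.

Inequality (7.5) follows from (2.4) and $j=1+O(t)$.

For (7.6), consider a product of a derivative of $\overline W$ and a derivative of $W$, of orders at most $k$ and total order at most $k+2$. Its norm $[\cdot]_t$ is at most $C(X_k(W)+X_k(\overline W))$. If one order equals $k$, this follows from Lemma 2.1(a). Otherwise, put the lower-order factor in $L^\infty$.

Apply a tangential $\partial^\beta$, $|\beta|\le k$, to (7.4). All commutator terms are such products, except for terms $c\,\partial_r\varphi$ in the first equation with

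$$
(c,\varphi)=(\partial^\gamma\bar u,\ \nabla_x\partial^{\beta-\gamma}\eta),\quad|\gamma|=1,\qquad\text{or}\qquad(c,\varphi)=(\nabla_x\cdot u,\ \partial^\beta\bar\eta).
$$

Write $c\,\partial_r\varphi=\partial_r(c\varphi)-\varphi\,\partial_rc$. Here $\varphi$ vanishes at $r=0$, $[\varphi]_t^+\le\mathcal N_k(W)+\mathcal N_k(\overline W)$, and $c,\partial_rc$ are bounded in $C^1$. So (7.3) controls the tangential derivatives.

For the other derivatives, apply $\partial^\gamma$, $|\gamma|\le k-1$, to

$$
D\partial_r\eta=-\bar h\nabla_x\cdot u,\qquad D\partial_r(\rho u)=-\rho S\cdot\nabla_xu-\Gamma\partial_r(\rho u)-\rho'\nabla_x\eta,
$$

and use (2.3). Together with (7.5), this proves (7.6).

If instead we treat all derivatives of $\overline W$ as smooth coefficients, the same argument gives the linear bound

$$
X_k(W;T)\le C(k,\overline W)\,m_k(W;0). \tag{7.7}
$$

Its constant involves only finitely many derivatives of $\overline W$ and the lower bound for $\mu_I(\overline W)$.

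### Step 3: the linear problem

We show that if $\overline W$ is smooth and $\mu_I(\overline W)>0$ on $[0,T]$, then (7.4) has a unique smooth solution on $[0,T]$ for each smooth datum.

First suppose that $\overline W$ and the datum are trigonometric polynomials in $x$, of degrees $L$ and $n_0$. Write (7.4) as $\partial_t(h,u)=\mathcal A(t)(h,u)$. For any $l$, use the norm $\sum_{i\le l}\theta^i\|\partial_r^i\cdot\|$.

If $\theta=\theta(l)$ is small, $\mathcal A(t)$ maps polynomials of degree $n$ to polynomials of degree at most $n+L$, with norm at most $C_0(1+n)$, where $C_0$ is independent of $l$. Indeed, a term in which $\partial_r$ falls on a coefficient or on an integral gains a factor $\theta$.

The $n$-th term of the Picard series is then bounded by a constant times

$$
\frac{(C_0t)^n}{n!}\prod_{i<n}(1+n_0+iL).
$$

The series therefore gives a smooth solution for $C_0Lt<1$, a time interval independent of the datum.

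By (7.7) and compactness, all smooth data have smooth solutions on this interval. Restarting finitely many times reaches $T$. For general $\overline W$, truncate its Fourier series in $x$ and use (7.7) and compactness again. Uniqueness also follows from (7.7).

### Step 4: smooth solutions of (I)

The norm $[\cdot]_t$ depends on the flow, which obstructs a direct iteration. We use a retarded mollifier, a device from [CKN].

Let $W_0$ be smooth with $\mu_I(W_0)>0$. By Borel's lemma, there is a smooth $W_a$, with $\eta_a|_{r=0}=0$, whose Taylor series at $t=0$ is the formal solution of (I). Let $\mathcal S_\delta$ be a standard mollifier in $x$ at scale $\delta$. We solve (7.4) with datum $W_0$ and

$$
\overline W(t)=W_a(t)+\mathcal S_\delta(W-W_a)(t-\delta),
$$

where $W-W_a$ is extended by zero to $t<0$.

On $[0,\delta]$ we have $\overline W=W_a$. So $W-W_a$ vanishes to infinite order at $t=0$, and its extension is smooth. Step 3 continues $W$ by steps of length $\delta$, as long as $\mu_I(\overline W)>0$.

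Clearly $m_k(\overline W;t+\delta)\le C_k+m_k(W;t)$. We also have

$$
\mathcal N_k(\overline W;t)\le C\big(C_k+\mathcal N_k(W;t)\big), \tag{7.8}
$$

where $C$ depends only on the space-time $C^1$ norm of $\bar u$. To see this, write $\Phi_t^*\varphi=\varphi\circ\Phi_t$. In Lagrangian variables, the retarded mollifier is the operator $K(t)=\Phi_{t+\delta}^*\mathcal S_\delta(\Phi_t^*)^{-1}$ followed by a delay, and the delay commutes with $J$. Moreover,

$$
\partial_tK=\Phi_{t+\delta}^*\Big(\big(\bar u(t+\delta)-\bar u(t)\big)\cdot\nabla_x\mathcal S_\delta+[\bar u(t)\cdot\nabla_x,\mathcal S_\delta]\Big)(\Phi_t^*)^{-1}.
$$

This is bounded on $L^2$ uniformly in $\delta$, at each level $r$, by Friedrichs' commutator lemma. Lemma 2.1(a) gives (7.8).

Suppose that $m_7(W;t)\le2m_7(W;0)+1$. Then $\overline W$ is bounded in $C^3$ up to time $t+\delta$. Since $\overline W(0)=W_0$, we have $\mu_I(\overline W)\ge\frac12\mu_I(W_0)$ up to time $\min(t+\delta,T)$, for $T$ small.

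By (7.6), (7.8) and Gronwall's lemma, $X_8(W;t)$ is bounded. Then (7.5) improves the assumed bound if $T$ is small. So the solution exists on an interval $[0,T]$ independent of $\delta$.

Since $k'\le k-2$ for $k\ge9$, induction in (7.6) bounds every $X_k$ on this interval, uniformly in $\delta$. As $\delta\to0$, a subsequence converges to a smooth solution of (I).

### Step 5: finite regularity and uniqueness

The first equation of (I) can be written as

$$
\partial_t\eta+u\cdot\nabla_x\eta+\int_0^r\big(\partial_r\eta\,\nabla_x\cdot u-\partial_ru\cdot\nabla_x\eta\big)\,dr'=0.
$$

With (7.1) and the trace theorem, this shows that each time derivative costs one derivative in the scale $|\cdot|_k$. Thus $m_k(W;0)\le C(|W_0|_k)$.

For a smooth solution of (I), repeat the bootstrap of Step 4 with $\overline W=W$. Its time $T$ now depends only on the quantities stated in Theorem 4. All derivatives stay bounded and $\mu_I$ stays bounded below, so Step 4 continues the solution to $[0,T]$. Moreover, $m_{k-1}(W;T)$ is bounded in terms of $|W_0|_k$ and $\mu_I(W_0)^{-1}$.

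Smooth data are dense for $|\cdot|_k$, as one sees by approximating $\eta|_{r=1}$ and $\eta-r\,\eta|_{r=1}$ separately. Compactness then gives a solution for a general datum, with the same bounds.

A solution with $|W|_7$ bounded is $C^3$ in space-time. Let $W_1$ be the solution just constructed and $W_2$ another with the same datum. The difference $W'=W_1-W_2$ solves (7.2) with $\overline W=W_1$ and

$$
g_0=-u'\cdot\nabla_xu_2-\Gamma u',\qquad g_1=-\eta'\nabla_x\cdot u_2,\qquad g_2=-u'\cdot\nabla_xh_2+\eta'\nabla_x\cdot\partial_ru_2.
$$

By (7.3) and Gronwall's lemma, $W'=0$.

Finally, for a convergent sequence of data, the uniform bound on $m_{k-1}$ makes the solutions precompact in $C([0,T];H^{k-2})$. Uniqueness identifies the limit. This proves continuous dependence. ∎

## References

[ABD] M. Adim, R. Bianchini, V. Duchêne, *Relaxing the sharp density stratification and columnar motion assumptions in layered shallow water systems*, arXiv:2405.14164.

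[BCD] R. Bianchini, M. Coti Zelati, M. Dolce, *Linear inviscid damping for shear flows near Couette in the 2D stably stratified regime*, Indiana Univ. Math. J. 71 (2022).

[BCE] R. Bianchini, M. Coti Zelati, L. Ertzbischoff, *Ill-posedness of the hydrostatic Euler–Boussinesq equations and failure of hydrostatic limit*, arXiv:2403.17857.

[BD] R. Bianchini, V. Duchêne, *On the hydrostatic limit of stably stratified fluids with isopycnal diffusivity*, Comm. Partial Differential Equations 49 (2024), 543–608.

[BL] J. Bergh, J. Löfström, *Interpolation Spaces*, Springer, 1976.

[Br] Y. Brenier, *Homogeneous hydrostatic flows with convex velocity profiles*, Nonlinearity 12 (1999).

[BS] J. L. Bona, R. Smith, *The initial-value problem for the Korteweg–de Vries equation*, Philos. Trans. Roy. Soc. London A 278 (1975).

[C+] L. Chumakova, F. E. Menzaque, P. A. Milewski, R. R. Rosales, E. G. Tabak, C. V. Turner, *Shear instability for stratified hydrostatic flows*, Comm. Pure Appl. Math. 62 (2009), 183–197.

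[CKN] L. Caffarelli, R. Kohn, L. Nirenberg, *Partial regularity of suitable weak solutions of the Navier–Stokes equations*, Comm. Pure Appl. Math. 35 (1982).

[DLS] B. Desjardins, D. Lannes, J.-C. Saut, *Normal mode decomposition and dispersive and nonlinear mixing in stratified fluids*, Water Waves 3 (2021).

[F] T. Fradin, *Well-posedness of the Euler equations in a stably stratified ocean in isopycnal coordinates*, arXiv:2406.13263.

[G] E. Grenier, *On the derivation of homogeneous hydrostatic equations*, M2AN Math. Model. Numer. Anal. 33 (1999).

[GILT] T. E. Ghoul, S. Ibrahim, Q. Lin, E. S. Titi, *On the effect of rotation on the life-span of analytic solutions to the 3D inviscid primitive equations*, Arch. Ration. Mech. Anal. 243 (2022).

[Ha] R. J. Hartman, *Wave propagation in a stratified shear flow*, J. Fluid Mech. 71 (1975).

[HN] D. Han-Kwan, T. T. Nguyen, *Ill-posedness of the hydrostatic Euler and singular Vlasov equations*, Arch. Ration. Mech. Anal. 221 (2016).

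[Ho] L. N. Howard, *Note on a paper of John W. Miles*, J. Fluid Mech. 10 (1961).

[KTVZ] I. Kukavica, R. Temam, V. Vicol, M. Ziane, *Local existence and uniqueness for the hydrostatic Euler equations on a bounded domain*, J. Differential Equations 250 (2011).

[Mi] J. W. Miles, *On the stability of heterogeneous shear flows*, J. Fluid Mech. 10 (1961).

[MW] N. Masmoudi, T. K. Wong, *On the $H^s$ theory of hydrostatic Euler equations*, Arch. Ration. Mech. Anal. 204 (2012).

[R] M. Renardy, *Ill-posedness of the hydrostatic Euler and Navier–Stokes equations*, Arch. Ration. Mech. Anal. 194 (2009).

[T] R. Temam, *On the Euler equations of incompressible perfect fluids*, J. Funct. Anal. 20 (1975).
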